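\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\ev}[1]{\mathbf{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Nearly parallel $\Gtwo$-structures on $S^7$ and $S^3\times S^4$]{Cohomogeneity one nearly parallel $\Gtwo$-structures on $S^7$ and $S^3\times S^4$}
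\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the nearly half-flat evolution equations with $\SU(2)^3$ symmetry as the motion of a plane triangle. By following the shape of this triangle, we prove that $S^7$ and $S^3\times S^4$ carry inhomogeneous nearly parallel $\Gtwo$-structures whose cones have holonomy equal to $\Spin(7)$. Neither structure is obtained by squashing a $3$-Sasakian metric.
\end{abstract}
\maketitle

\section*{Introduction}
A nearly parallel $\Gtwo$-manifold is a $7$-manifold whose Riemannian cone has a torsion-free $\Spin(7)$-structure. Such a manifold is Einstein with positive scalar curvature, and it is called \emph{proper} if the holonomy of the cone is all of $\Spin(7)$. The simply connected examples that are not proper are Einstein-Sasaki, and these are plentiful, even on the sphere \cite{BGK}. Proper examples are harder to find. The homogeneous ones are the squashed $7$-sphere, the Aloff-Wallach spaces and the Berger space $\SO(5)/\SO(3)$ \cite{FKMS}. Further examples are obtained by squashing $3$-Sasakian metrics \cite{FKMS,GS}, and an inhomogeneous one on the Berger space has just been found by Salamon and Singhal \cite{SS}. All of these have $b_3=0$. To our knowledge, the squashed metric has so far been the only known proper example on $S^7$, and no nearly parallel structure has been known on $S^3\times S^4$.

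It is natural to look for more examples among manifolds of cohomogeneity one. Cleyton and Swann \cite{CS} showed that nothing new and complete arises when the group is simple. Podest\`a \cite{Podesta} then considered the group $\SU(2)^3$. He constructed a one-parameter family of incomplete invariant structures on $S^3\times\R^4$, two members of which extend to the round and the squashed sphere. He left open whether any other member extends to a compact manifold, and reported numerical evidence that none does. In this paper we show that at least two others do. We prove that \emph{both $S^7$ and $S^3\times S^4$ carry a proper nearly parallel $\Gtwo$-structure whose isometry group is locally isomorphic to $\SU(2)^3$ and acts with cohomogeneity one} (Theorem~\ref{thm:Main}). In particular, $\R^8\setminus\{0\}$ has a conical metric with holonomy $\Spin(7)$ other than the cone over the squashed sphere. The proof uses no numerical computation.

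In terms of spinors, a nearly parallel structure amounts to a real Killing spinor, just like an Einstein-Sasaki structure in five dimensions or a nearly-K\"ahler structure in six. Our result is thus the seven-dimensional counterpart of the theorem of Foscolo and Haskins \cite{FH}, who found inhomogeneous nearly-K\"ahler structures on $S^6$ and $S^3\times S^3$.

We follow the plan used by Conti \cite{Conti} for Einstein-Sasaki $5$-manifolds. One describes the invariant structures induced on a principal orbit, lets them evolve in the sense of Hitchin \cite{Hitchin}, and decides which solutions extend across two special orbits. In our case the evolution equations are those of \cite{FIMU}, and we cannot integrate them explicitly. We replace integration with two ideas taken from \cite{FH}, where they are in turn inspired by B\"ohm \cite{Bohm}. The first is to close up a solution by reflecting it in the orbit of maximal volume. The second is to compare solutions having a small special orbit with a sine cone.

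What makes these ideas effective here is a description of the invariant structures by plane triangles. A solution closes up if its triangle is isosceles on the orbit of maximal volume. On the way to that orbit the shape of the triangle turns about the equilateral one, by an angle which equals $\pi/3$ for the round sphere and tends to $3\pi/2$ as the special orbit shrinks. Every multiple of $\pi/3$ corresponds to an isosceles triangle, and the values $\pi$ and $4\pi/3$ give the new structures.

\section{Nearly parallel $\Gtwo$-structures and hypersurfaces}
An $\SU(3)$-structure on a $6$-manifold $M$ is a pair of forms that can be written locally as
\begin{equation}\label{eqn:SU3}
\omega=\frac i2\sum_a\Theta^a\wedge\bar\Theta^a,\qquad \Omega=\Theta^{123},
\end{equation}
where $\Theta^1,\Theta^2,\Theta^3$ is a complex coframe and $\Theta^{123}$ stands for $\Theta^1\wedge\Theta^2\wedge\Theta^3$. A one-parameter family of such structures defines a $\Gtwo$-structure on the product of an interval with $M$, by
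\begin{equation}\label{eqn:phi}
\varphi=dt\wedge\omega+\re\Omega,\qquad *\varphi=\tfrac12\omega^2-dt\wedge\im\Omega .
\end{equation}
The metric is $dt^2+\sum_a\abs{\Theta^a}^2$. We normalize the nearly parallel condition as $d\varphi=4*\varphi$, so that the Einstein constant is $6$. Separating the terms that contain $dt$, we see that this condition is equivalent to the \emph{nearly half-flat evolution equations} \cite{FIMU}
\begin{equation}\label{eqn:Evolution}
d\re\Omega=2\omega^2,\qquad \partial_t\re\Omega=d\omega-4\im\Omega .
\end{equation}

Let $\ev M$ be a compact, simply connected $7$-manifold. A $\Gtwo$-structure on $\ev M$ is determined by its metric and a unit real spinor $\psi$, and it is nearly parallel exactly when $\psi$ is Killing. Suppose that this is the case, and that $\ev M$ is not the round sphere. Then the space $\mathcal K$ of real Killing spinors has dimension $1$, $2$ or $3$, according to whether the cone has holonomy $\Spin(7)$, $\SU(4)$ or $\Sp(2)$ \cite{Bar,FKMS}. As in \cite{Conti}, one obtains information by letting isometries act on $\mathcal K$.

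\begin{lemma}\label{lemma:Proper}
Let $\ev M$ be a compact, simply connected nearly parallel $\Gtwo$-manifold other than the round sphere. Let a compact, simply connected Lie group $G$ act on $\ev M$ preserving $\varphi$. Suppose that the stabilizer of some point fixes no non-zero tangent vector. Then $\ev M$ is proper, and the identity component of its isometry group preserves $\varphi$.
\end{lemma}
\begin{proof}
The group $G$ acts orthogonally on $\mathcal K$ and fixes $\psi$. The orthogonal complement of $\psi$ has dimension at most two and $G$ is semisimple, so the whole action is trivial. A non-zero element of this complement is orthogonal to $\psi$ at each point, because elements of $\mathcal K$ have constant inner products. It therefore has the form $X\cdot\psi$, where $X$ is an invariant vector field without zeros. This contradicts the hypothesis, so $\mathcal K=\R\psi$. A connected group of isometries must then fix $\psi$ up to sign, and hence it preserves $\varphi$.
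\end{proof}

\section{The group diagrams}\label{sec:Diagrams}
From now on $G=\SU(2)^3$, and $K\cong\SU(2)$ is the diagonal subgroup. We identify $\SU(2)$ with the unit sphere $S^3$ in the quaternions $\HH$. For $\{j,k,l\}=\{1,2,3\}$ set
\[H_j=\{(g_1,g_2,g_3)\in G\mid g_k=g_l\}\supset K .\]
The tube about the special orbit $G/H_1$ is $\HH\times S^3$, with the action
\begin{equation}\label{eqn:Tube}
g\cdot(x,y)=(g_1xg_3^{-1},\,g_2yg_3^{-1}).
\end{equation}
We identify the complement of $\{0\}\times S^3$ with $(0,\infty)\times G/K$ by $(t,gK)\mapsto g\cdot(t,1)$, so that $t=\abs x$. Notice that $H_1$ fixes no non-zero tangent vector at $(0,1)$. The tubes about $G/H_2$ and $G/H_3$ are obtained by permuting the factors of $G$.

Attaching the tube about $G/H_1$ to one end of $(0,L)\times G/K$, and the tube about $G/H_j$ to the other, gives the compact cohomogeneity one manifold with diagram $K\subset\{H_1,H_j\}\subset G$. Two cases will occur.
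\begin{itemize}
\item For $j=1$ we obtain $S^4\times S^3\subset(\HH\oplus\R)\times S^3$, where $G$ acts by \eqref{eqn:Tube} and trivially on $\R$.
\item For $j=3$ we obtain the standard sphere $S^7\subset\HH^2$, with the action $g\cdot(x,y)=(g_1xg_2^{-1},g_3yg_2^{-1})$. Indeed, the stabilizers along the curve $(\sin s,\cos s)$, $0\leq s\leq\pi/2$, are $H_1$, $K$ and $H_3$.
\end{itemize}

\section{Solutions on $S^3\times S^3$}
In this section we write \eqref{eqn:Evolution} on $G/K\cong S^3\times S^3$ in a way that treats the three factors of $G$ symmetrically.

Let $\sigma_j=g_j^{-1}dg_j$, and let $\sigma_j^a$ be its components in the basis of $\lie{su}(2)=\im\HH$ formed by one half of the three imaginary units. Then $d\sigma_j^a=-\sigma_j^{bc}$, where $(a,b,c)$ always denotes a cyclic permutation of $(1,2,3)$. Consider triples $u=(u_1,u_2,u_3)\in\C^3$ such that
\[u_1+u_2+u_3=0,\qquad \Delta=\im(\bar u_1u_2)>0 ,\]
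and set
\[\Theta=u_1\sigma_1+u_2\sigma_2+u_3\sigma_3 .\]
This form vanishes on the fibres of $G\to G/K$, and $K$ acts on its components $\Theta^a$ through $\SO(3)\subset\SU(3)$. Hence \eqref{eqn:SU3} defines an invariant $\SU(3)$-structure on $G/K$. The structure does not change if $u$ is multiplied by a cube root of unity.

We think of the $u_j$ as the sides of a triangle, whose area is $\Delta/2$. Place its circumcentre at the origin, and denote the vertices by $v_j$, so that
\[u_1=v_2-v_3,\quad u_2=v_3-v_1,\quad u_3=v_1-v_2,\qquad \abs{v_j}=R .\]
Let $\theta_j$ be the angle at $v_j$. The vertices are in anticlockwise order, so $v_2/v_1=e^{2i\theta_3}$ and $\arg(u_2/u_1)=\pi-\theta_3$, and cyclically. Define
\[h=v_1+v_2+v_3,\qquad N=\frac{u_1u_2u_3}{4\Delta^2},\qquad D=1+\frac{\abs h^2}{R^2}=4+2\sum_j\cos2\theta_j .\]
Thus $D\geq1$, and $h=0$ only for equilateral triangles.

\begin{lemma}\label{lemma:Structure}
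With $\Xi=\sum_a\Theta^{bc}\wedge\bar\Theta^a$, we have
\[d\omega=-\re\Bigl(\frac{\bar h}{2\Delta}\,\Xi\Bigr)+3\re(i\bar N\Omega),\qquad d\Omega=-2N\omega^2 .\]
Moreover
\begin{equation}\label{eqn:ubar}
\bar u_j/u_j=2i\Delta\bar Nv_j/R^2 .
\end{equation}
\end{lemma}
\begin{proof}
Expanding in terms of the vertices, one finds
\begin{equation}\label{eqn:Sums}
\sum u_jv_j=0,\qquad \sum u_j\bar v_j=2i\Delta,\qquad \sum u_jv_j^2=-u_1u_2u_3=-4\Delta^2N .
\end{equation}
Let $e=v_1v_2v_3$. Then
\[\bar v_j^2=\bar h\bar v_j-(\bar v_1\bar v_2+\bar v_2\bar v_3+\bar v_3\bar v_1)+\bar e\,v_j/R^2,\]
and so $\sum u_j\bar v_j^2=2i\Delta\bar h$. We also have $\bar u_j=-R^2v_ju_j/e$. Substituting this in the conjugate of the last identity of \eqref{eqn:Sums} gives $R^4/e=-2i\Delta\bar N$, which proves \eqref{eqn:ubar}.

Now set
\[s_j=\frac{\im(\bar v_j\Theta)}{\Delta}=\frac{\bar v_j\Theta-v_j\bar\Theta}{2i\Delta}.\]
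Then $s_2-s_3=\im(\bar u_1\Theta)/\Delta=\sigma_2-\sigma_3$, and cyclically. Hence $A=\sigma_j-s_j$ does not depend on $j$. From $d\sigma_j=-\frac12[\sigma_j,\sigma_j]$ we get
\[d\Theta+[A,\Theta]=-\frac12\sum u_j[s_j,s_j].\]
The coefficient of $[\Theta,\bar\Theta]$ on the right is a multiple of $\sum u_j\abs{v_j}^2=0$. The remaining terms give
\[d\Theta^a+[A,\Theta]^a=\frac{i\bar h}{2\Delta}\Theta^{bc}-N\bar\Theta^{bc}.\]
Since $\omega$ and $\Omega$ are $\SO(3)$-invariant expressions in the $\Theta^a$, the term in $A$ does not contribute to their differentials. Therefore
\[d\omega=-\im\Bigl(\frac{i\bar h}{2\Delta}\Xi-3N\bar\Omega\Bigr),\qquad d\Omega=-N\sum_a\bar\Theta^{bc}\wedge\Theta^{bc}=-2N\omega^2 .\qedhere\]
\end{proof}

The first equation of \eqref{eqn:Evolution} therefore reads $\re N=-1$. Let $\mathcal S$ be the set of triples that satisfy it. This is a smooth hypersurface, because $N$ is homogeneous of degree $-1$. On $\mathcal S$ we write
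\[N=-1+i\nu=\frac{ie^{i\chi}}{\sin\chi},\qquad \nu=\cot\chi,\qquad 0<\chi<\pi .\]
It will be convenient to abbreviate
\[\theta=\theta_1,\qquad \delta=\theta_2-\theta_3 .\]
For any triangle $\abs{u_j}=2R\sin\theta_j$ and $\Delta=4R^2\sin\theta_1\sin\theta_2\sin\theta_3$, and the argument of $N$ is $3\arg u_1+\delta$. It follows that a point of $\mathcal S$ is determined by $(\theta_1,\theta_2,\theta_3,\chi)$ up to a cube root of unity. One of the three choices is
\begin{equation}\label{eqn:u}
\left\{
\begin{gathered}
u_1=-2iR\sin\theta_1\,e^{i(\chi-\delta)/3},\qquad u_2=2R\sin\theta_2\,e^{i(\theta+\delta)/2}e^{i(\chi-\delta)/3},\\
R=\frac{\sin\chi}{8\sin\theta_1\sin\theta_2\sin\theta_3}.
\end{gathered}\right.
\end{equation}

\begin{proposition}\label{prop:Triangle}
Let $\theta_j(t)$ be the angles of a triangle, and let $0<\chi(t)<\pi$. Suppose that $\chi'=D$ and
\begin{equation}\label{eqn:Angles}
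\theta_1'=\cos2\theta_3-\cos2\theta_2+\cot\chi\,(2\sin2\theta_1-\sin2\theta_2-\sin2\theta_3),
\end{equation}
together with the cyclic permutations of \eqref{eqn:Angles}. Then \eqref{eqn:u} and \eqref{eqn:phi} define an invariant nearly parallel $\Gtwo$-structure. Moreover
\begin{equation}\label{eqn:logu}
u_1'/u_1=\tfrac43i+(i-\nu)(e^{2i\theta_2}+e^{-2i\theta_3}),
\end{equation}
and cyclically. The only umbilic principal orbits are those where the triangle is equilateral.
\end{proposition}
\begin{proof}
Along $\mathcal S$, consider the vector field given by
\begin{equation}\label{eqn:uFlow}
u_j'=\Bigl(\nu+\frac i3\Bigr)u_j-\frac{\bar h}{2\Delta}\,\bar u_j .
\end{equation}
We first show that it is tangent to $\mathcal S$. We have $-i\bar N=i-\nu$ and
\[\bar hv_1/R^2=1+e^{2i\theta_2}+e^{-2i\theta_3},\]
so \eqref{eqn:ubar} turns \eqref{eqn:uFlow} into \eqref{eqn:logu}. The real-linear map of $\C$ that appears in \eqref{eqn:uFlow} has trace $2\nu$, and so $\Delta'=2\nu\Delta$. Summing the three equations \eqref{eqn:logu}, we find
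\[N'/N=4i+(i-\nu)(D-4)-4\nu=(i-\nu)D,\]
that is, $N'=-i(1+\nu^2)D$. Hence $\re N$ is preserved, and $\chi'=D$.

Next, $\theta_1'=\im(u_2'/u_2-u_3'/u_3)$, which is \eqref{eqn:Angles}. Since $(\theta,\delta,\chi)$ are coordinates on each sheet of $\mathcal S$, the curve $u(t)$ of the statement is an integral curve of \eqref{eqn:uFlow}. Along this curve
\[\partial_t\Theta=\Bigl(\nu+\frac i3\Bigr)\Theta-\frac{\bar h}{2\Delta}\bar\Theta,\qquad \partial_t\Omega=(3\nu+i)\Omega-\frac{\bar h}{2\Delta}\Xi .\]
As $3\nu+i=3i\bar N+4i$, Lemma~\ref{lemma:Structure} shows that both equations \eqref{eqn:Evolution} hold. The formula for $\partial_t\Theta$ also shows that the principal curvatures of an orbit are $\nu\pm\abs h/2\Delta$.
\end{proof}

\begin{remark}
The equilateral triangle with $\chi=t$ is a solution; it is the sine cone over the homogeneous nearly-K\"ahler $S^3\times S^3$ \cite{FIMU}. In general $\Delta'=2\Delta\cot\chi$, so the orbit of maximal volume is the one where $\chi=\pi/2$.
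\end{remark}

\section{The local solutions}
The equations of Proposition~\ref{prop:Triangle} are singular at $\chi=0$. We introduce a new time $\tau$ by $dt=\sin\chi\,d\tau$, and denote $d/d\tau$ by a dot. The equations become
\begin{equation}\label{eqn:Z}
\left\{
\begin{aligned}
\dot\theta&=2\sin\theta\,\bigl(\sin\chi\sin\delta+\cos\chi\,(2\cos\theta-\cos\delta)\bigr),\\
\dot\delta&=2\sin\chi\,(\cos2\theta+\cos\theta\cos\delta)-6\cos\chi\cos\theta\sin\delta,\\
\dot\chi&=D\sin\chi,\qquad D=2+4\cos\theta\,(\cos\theta-\cos\delta).
\end{aligned}\right.
\end{equation}
They define a bounded, real analytic vector field $Z$ on $\R^3$, which is an odd function of $(\theta,\delta,\chi)$. The plane $\theta_1=0$ is invariant under $Z$, and by cyclic symmetry so are the planes $\theta_2=0$ and $\theta_3=0$. The line $\delta=\chi=0$ is invariant, and so is the line $\theta=\pi/3$, $\delta=0$ of equilateral triangles.

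The origin is a zero of $Z$, with linearization
\[\dot\theta=2\theta,\qquad \dot\delta=4\chi-6\delta,\qquad \dot\chi=2\chi .\]
Its unstable manifold is therefore an analytic surface, on which the linear part of $Z$ is twice the identity. There are no resonances, so by Poincar\'e's theorem the restriction of $Z$ to this surface is analytically conjugate to its linear part (see \cite{IY} for both results). Thus there is an analytic map $F\colon\R^2\to\R^3$, defined near the origin and then extended by the flow, such that
\[F(0)=0,\qquad dF_0(p,q)=(p,q,2q),\]
and every curve $\tau\mapsto F(e^{2\tau}p,e^{2\tau}q)$ is an integral curve of $Z$.

These conditions determine the Taylor series of $F$ recursively, because $2n$ is not an eigenvalue of the linearization for $n\geq2$. They are also satisfied by $-F(-p,-q)$, so $F$ is odd. Finally, $F(p,0)$ lies on the invariant line $\delta=\chi=0$, since near the origin this line is contained in the unstable manifold.

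For $\kappa>0$, define
\[c_\kappa(s)=F(\kappa s,s),\qquad s\geq0 .\]

\begin{lemma}\label{lemma:Local}
For $s>0$ the curve $c_\kappa$ consists of non-degenerate, non-equilateral triangles, and along it $\chi$ increases from $0$ to $\pi$. After reparametrization it solves the equations of Proposition~\ref{prop:Triangle}. The functions $\theta,\delta,\chi$ are odd and analytic in $t$ near $t=0$, with
\begin{equation}\label{eqn:Expansion}
\theta=\kappa t+O(t^3),\qquad \delta=t+O(t^3),\qquad \chi=2t+O(t^3).
\end{equation}
\end{lemma}
\begin{proof}
For small $s>0$ the functions $\theta_1$ and $\chi$ are small and positive, while $\theta_2$ and $\theta_3$ are close to $\pi/2$. An integral curve cannot enter the invariant planes $\theta_j=0$, or the invariant line of equilateral triangles. The claim on $\chi$ follows from $\dot\chi\geq\sin\chi$.

Since $ds=2s\,d\tau$, we have $dt/ds=\sin\chi/2s$. This is an even analytic function of $s$, equal to $1$ at the origin. So $t=s+O(s^3)$ is odd and analytic in $s$, and the rest follows.
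\end{proof}

For example, $\theta=\delta=t$, $\chi=2t$ is a solution, as one sees from \eqref{eqn:Z}. It tends to the origin as $\tau\to-\infty$, and so it is $c_1$. Here the triangle is right-angled, and the metric is that of the round sphere.

\section{Extending across the special orbit}
We now show that each $c_\kappa$ closes up smoothly at $t=0$. This recovers the family of \cite{Podesta}, in a parametrization suited to the limit $\kappa\to\infty$.

\begin{proposition}\label{prop:Extends}
The structure defined by $c_\kappa$ extends to a smooth nearly parallel $\Gtwo$-structure on a neighbourhood of $\{0\}\times S^3$ in $\HH\times S^3$. The special orbit is totally geodesic, with constant curvature $\kappa^2$.
\end{proposition}
\begin{proof}
We have $\sin\theta_2=\cos\frac12(\theta-\delta)$ and $\sin\theta_3=\cos\frac12(\theta+\delta)$. By Lemma~\ref{lemma:Local}, these functions and $R$ are even and analytic in $t$, with $R(0)=1/4\kappa$. Then \eqref{eqn:u} shows that $u$ is analytic at $t=0$, and that
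\[u(-t)=\overline{u(t)},\qquad u_1=-\tfrac i2t+O(t^2),\qquad u_2(0)=\tfrac1{2\kappa}.\]
So the real part of any monomial in $u_1,u_2$ is even, whereas $\Delta=t/4\kappa+O(t^3)$ is odd. It follows that the functions
\begin{equation}\label{eqn:Even}
\frac{\Delta}{t},\qquad \frac{\re u_1^3}{t^4},\qquad \frac{\re(u_1^2u_2)+\frac12t\Delta}{t^4},\qquad \frac{\re(u_1u_2^2)}{t^2},\qquad \re u_2^3
\end{equation}
are even and analytic at $t=0$. For the third one, note that $\re(u_1^2u_2)=-t^2/8\kappa+O(t^4)$. Hence all of them are smooth functions of $x\in\HH$.

We compute on the section $g_3=1$ of $G\to G/K$. There $\sigma_3=0$, $\sigma_2=\bar y\,dy$ and $\sigma_1=\im(\bar x\,dx)/t^2$. The forms $t^2\sigma_1^a$ are smooth on $\HH$. So is $t^4\sigma_1^{123}$, which is a constant multiple of the contraction of the volume form with the radial vector field. Using $\omega=\Delta\sum_a\sigma_1^a\wedge\sigma_2^a$ and $d(t^2\sigma_1^a)=2t\,dt\wedge\sigma_1^a-t^2\sigma_1^{bc}$, we obtain
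\begin{multline*}
\varphi=\frac{\Delta}{2t}\sum_a d(t^2\sigma_1^a)\wedge\sigma_2^a+\bigl(\re(u_1^2u_2)+\tfrac12t\Delta\bigr)\sum_a\sigma_1^{bc}\wedge\sigma_2^a\\
+\re(u_1^3)\,\sigma_1^{123}+\re(u_1u_2^2)\sum_a\sigma_1^a\wedge\sigma_2^{bc}+\re(u_2^3)\,\sigma_2^{123}.
\end{multline*}
By \eqref{eqn:Even}, every term is smooth.

Let $x^0,\dots,x^3$ be the real coordinates on $\HH$. Along the curve $(x,y)=(t,1)$ we have $dt=dx^0$ and $\sigma_1^a=2dx^a/t$. Hence, as $t\to0$,
\[\Theta^a\to\frac1{2\kappa}\sigma_2^a-i\,dx^a .\]
The adapted coframe thus converges to a coframe. So $\varphi$ defines a $\Gtwo$-structure at $(0,1)$, and by invariance along the whole special orbit. The equation $d\varphi=4*\varphi$ holds there by continuity.

The special orbit is the fixed point set of the first factor of $G$, so it is totally geodesic. Its metric is $\sum_a(\sigma_2^a)^2/4\kappa^2$, which is the round metric of radius $1/\kappa$.
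\end{proof}

\section{Closing up}
Let $T=T(\kappa)$ be the value of $t$ at which $\chi=\pi/2$ along $c_\kappa$. The following is the analogue of the doubling argument of \cite{FH}; the symmetries that it uses appear in \cite{Podesta}.

\begin{lemma}\label{lemma:Reflection}
Suppose that $\theta_j(T)=\theta_k(T)$ for some $j\neq k$, and let $\rho$ be the transposition $(j\,k)$. Then $c_\kappa$ defines an invariant nearly parallel $\Gtwo$-structure on the compact manifold with diagram $K\subset\{H_1,H_{\rho(1)}\}\subset G$. Moreover $\abs{u_l(2T-t)}=\abs{u_{\rho(l)}(t)}$ for $l=1,2,3$.
\end{lemma}
\begin{proof}
The equations of Proposition~\ref{prop:Triangle} are unchanged if one reverses $t$, replaces $\chi$ with $\pi-\chi$, and transposes two of the angles. By uniqueness of solutions, $c_\kappa$ is defined for $0<t<2T$, and
\[\theta_l(2T-t)=\theta_{\rho(l)}(t),\qquad \chi(2T-t)=\pi-\chi(t).\]
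Define $\hat u_l=\bar u_{\rho(l)}$. The triple $\hat u$ has the same $\Delta$ as $u$, the conjugate value of $N$, and angles $\theta_{\rho(l)}$. So $\hat u(t)$ equals $u(2T-t)$ up to a cube root of unity, which proves the last claim.

Let $\rho$ act on $G$ and $G/K$ by exchanging two factors. The form $\Theta$ associated to $\hat u$ is $\rho^*\bar\Theta$, and therefore
\[\omega(2T-t)=-\rho^*\omega(t),\qquad \Omega(2T-t)=\rho^*\bar\Omega(t).\]
By \eqref{eqn:phi}, the diffeomorphism $(t,m)\mapsto(2T-t,\rho(m))$ of $(0,2T)\times G/K$ preserves $\varphi$. It exchanges the two ends, and it is equivariant with respect to the automorphism $\rho$ of $G$, which takes $H_1$ to $H_{\rho(1)}$. Thus Proposition~\ref{prop:Extends} applies at both ends.
\end{proof}

To detect isosceles triangles, we describe the shape by the complex number
\[z=\sqrt3\,\Bigl(\frac\pi3-\theta\Bigr)+i\delta ,\]
which vanishes only at the equilateral triangle. Since $\theta_2$ and $\theta_3$ equal $\frac12(\pi-\theta\pm\delta)$, we have
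\begin{equation}\label{eqn:Isosceles}
\arg z\in\pi\Z\ \Longrightarrow\ \theta_2=\theta_3,\qquad\quad \arg z\in\tfrac\pi3+\pi\Z\ \Longrightarrow\ \theta_1=\theta_3 .
\end{equation}
By Lemma~\ref{lemma:Local}, $z(c_\kappa(s))$ is a continuous function of $(\kappa,s)\in(0,\infty)\times[0,\infty)$ without zeros, and it equals $\pi/\sqrt3$ for $s=0$. Let $\arg z$ be the continuous determination of its argument that vanishes for $s=0$. Define $\Phi(\kappa)$ to be the value of $\arg z$ at the point of $c_\kappa$ where $\chi=\pi/2$. The curve crosses this plane exactly once, and transversally, so $\Phi$ is continuous.

\begin{proposition}\label{prop:Winding}
We have $\Phi(1)=\pi/3$ and $\lim_{\kappa\to\infty}\Phi(\kappa)=3\pi/2$.
\end{proposition}
\begin{proof}
On $c_1$ we have $z=\sqrt3(\pi/3-t)+it$ and $T=\pi/4$. So $z$ stays in the upper half-plane for $0<t\leq T$, and it ends at $\frac\pi{12}(\sqrt3+3i)$. This gives $\Phi(1)=\pi/3$.

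For the limit, we expand \eqref{eqn:Z} about the line $z=0$. To first order in $\alpha=\theta-\pi/3$ and $\delta$,
\[\dot\alpha=\sqrt3\,\delta\sin\chi-3\alpha\cos\chi,\qquad \dot\delta=-3\sqrt3\,\alpha\sin\chi-3\delta\cos\chi .\]
Hence there is a constant $C\geq1$ such that, for all triangles and all $\chi$,
\[\abs{\dot z-3(i\sin\chi-\cos\chi)z}\leq C\abs z^2,\qquad \abs{D-1}\leq C\abs z .\]
Since $\dot\chi=D\sin\chi$, this implies
\begin{equation}\label{eqn:Estimates}
\frac d{d\tau}\log\abs z\leq-3\cos\chi+C\abs z,\qquad \abs{\frac d{d\tau}(\arg z-3\chi)}\leq4C\abs z .
\end{equation}

Fix $0<r<1/8C$. On the line $\delta=\chi=0$ the equations reduce to
\[\dot\theta=2\sin\theta\,(2\cos\theta-1).\]
So $z(F(p,0))$ is real, and it decreases from $\pi/\sqrt3$ to $0$ as $p$ goes from $0$ to $\infty$. Choose $p_0$ such that $z(F(p_0,0))=r$. As $\kappa\to\infty$, the curves $c_\kappa(p/\kappa)=F(p,p/\kappa)$ converge to $F(p,0)$ uniformly for $0\leq p\leq p_0$. Therefore, for all large $\kappa$, the curve $c_\kappa$ passes through a point at which
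\[\abs z<2r,\qquad \chi<\pi/3,\qquad \abs{\arg z-3\chi}<r .\]
We estimate $\int\abs z\,d\tau$ from this point to the plane $\chi=\pi/2$, in two stages.

While $\chi\leq\pi/3$ and $\abs z\leq2r$, the first inequality of \eqref{eqn:Estimates} gives $\frac d{d\tau}\log\abs z\leq-1$. So $\abs z$ stays below $2r$ and decays exponentially until $\chi=\pi/3$. This stage contributes at most $2r$, however long it lasts.

The stage $\pi/3\leq\chi\leq\pi/2$ lasts less than one unit of $\tau$, because $\dot\chi\geq\sqrt3/2$. During it, $\frac d{d\tau}\log\abs z\leq\frac12$ as long as $\abs z\leq4r$. Since $2\sqrt e<4$, the bound $\abs z<4r$ holds throughout, and this stage contributes at most $4r$.

The second inequality of \eqref{eqn:Estimates} now gives
\[\abs{\Phi(\kappa)-3\pi/2}\leq(1+24C)r\]
for all large $\kappa$. As $r$ is arbitrarily small, the proof is complete.
\end{proof}

\begin{remark}
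Geometrically, the curve $F(p,0)$ represents the metric of Bryant and Salamon \cite{BS} on $S^3\times\R^4$, which appears at small scale in place of a vertex of the sine cone. The proof does not depend on this interpretation.
\end{remark}

\section{The compact metrics}
By Proposition~\ref{prop:Winding} and the intermediate value theorem, there are $\kappa_1,\kappa_2>1$ such that
\[\Phi(\kappa_1)=\pi,\qquad \Phi(\kappa_2)=\tfrac43\pi .\]
By \eqref{eqn:Isosceles}, Lemma~\ref{lemma:Reflection} applies to $\kappa_1$ with $\rho=(2\,3)$, and to $\kappa_2$ with $\rho=(1\,3)$. According to Section~\ref{sec:Diagrams}, we obtain nearly parallel $\Gtwo$-structures on $S^3\times S^4$ and on $S^7$ respectively. It remains to distinguish them from the known ones.

\begin{lemma}\label{lemma:Length}
For either structure, no non-zero element of the Lie algebra $\lie g$ of $G$ induces a Killing field of constant length.
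\end{lemma}
\begin{proof}
Let $X=(X_1,X_2,X_3)\in\lie g$, and set $Y_j=\Ad(g_j^{-1})X_j$. At the point $(t,gK)$ the form $\Theta$ takes the value $\sum u_jY_j$ on the induced field. The squared length of the field is therefore
\[\sum_j\abs{u_j}^2\abs{X_j}^2+2\sum_{j<k}\re(u_j\bar u_k)\langle Y_j,Y_k\rangle .\]
Suppose that this is constant. Averaging over $g_l$, where $\{j,k,l\}=\{1,2,3\}$, we see that each term $\re(u_j\bar u_k)\langle Y_j,Y_k\rangle$ is constant on every orbit. By \eqref{eqn:Expansion},
\[2\theta_1=2\kappa t+O(t^3),\quad 2\theta_2=\pi-(\kappa-1)t+O(t^3),\quad 2\theta_3=\pi-(\kappa+1)t+O(t^3).\]
As $\kappa>1$, the triangle is acute for small $t>0$, and so $\re(u_j\bar u_k)\neq0$. It follows that at most one of the $X_j$ is non-zero. Thus it suffices to show that none of the functions $\abs{u_j}$ is constant.

This is clear for $u_1$, which vanishes at $t=0$. For $u_2$, the real part of \eqref{eqn:logu} gives
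\begin{align*}
(\log\abs{u_2})'&=-\nu(\cos2\theta_3+\cos2\theta_1)-\sin2\theta_3+\sin2\theta_1\\
&=\tfrac14(3\kappa+5)(\kappa-1)\,t+O(t^3),
\end{align*}
which is not identically zero. Finally, $\abs{u_3(2T-t)}=\abs{u_{\rho(3)}(t)}$, and $\rho(3)\in\{1,2\}$ in both cases.
\end{proof}

\begin{theorem}\label{thm:Main}
Each of the manifolds $S^7$ and $S^3\times S^4$, with its standard smooth structure, carries a nearly parallel $\Gtwo$-structure with the following properties:
\begin{itemize}
\item it is proper, that is, the holonomy of its cone is $\Spin(7)$;
\item the identity component of its isometry group is $\SU(2)^3/\{\pm1\}$, and it acts with cohomogeneity one, so that the metric is not homogeneous;
\item the metric is not obtained by squashing a $3$-Sasakian metric.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\ev M$ be one of the two manifolds constructed above. Its Einstein constant is $6$, and by Proposition~\ref{prop:Extends} it has a totally geodesic submanifold of curvature $\kappa^2>1$. So $\ev M$ is not the round sphere. The stabilizer $H_1$ fixes no non-zero tangent vector. By Lemma~\ref{lemma:Proper}, $\ev M$ is proper, and the identity component $\mathcal I$ of its isometry group preserves $\varphi$.

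Suppose that $\mathcal I$ is transitive. By \cite{FKMS}, a compact, simply connected, homogeneous proper nearly parallel $\Gtwo$-manifold is the squashed sphere, an Aloff-Wallach space or the Berger space. The Aloff-Wallach spaces have $b_2=1$ and the Berger space has $H^4=\Z_{10}$, so $\ev M$ must be the squashed sphere. Then $\mathcal I$ has Lie algebra $\lie{sp}(2)\oplus\lie{sp}(1)$, where the second summand generates the Hopf action and consists of Killing fields of constant length. Having rank three, $\lie g$ contains a Cartan subalgebra of this Lie algebra, and so it contains a non-zero element of $\lie{sp}(1)$. This contradicts Lemma~\ref{lemma:Length}.

Therefore the principal orbits of $G$ are also orbits of $\mathcal I$. The identity component of the stabilizer in $\mathcal I$ of a point on such an orbit fixes the unit normal. It is thus a connected subgroup of $\SU(3)$, and it contains the image $\SO(3)$ of $K$. Since $\lie{so}(3)$ is a maximal subalgebra of $\lie{su}(3)$, this subgroup is $\SO(3)$ or $\SU(3)$. In the second case the orbit would be umbilic, which is ruled out by Proposition~\ref{prop:Triangle} and Lemma~\ref{lemma:Local}. So $\mathcal I$ has dimension $9$, and it is the image $G/\{\pm1\}$ of $G$.

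Finally, the characteristic vector fields of a $3$-Sasakian structure remain Killing fields of constant length for the squashed metric. We have just seen that every Killing field on $\ev M$ comes from $\lie g$, so by Lemma~\ref{lemma:Length} no such field exists.
\end{proof}

\begin{remark}
The value $\Phi=2\pi/3$ is also attained, and it accounts for the squashed sphere. In our variables, the explicit expression given in \cite{Podesta} for that metric becomes $c_{5/3}$, namely
\[\tan\theta_1=\sqrt5\tan w,\qquad \tan\theta_2=\sqrt5\cot w,\qquad \nu=\tfrac{\sqrt5}3\cot2w,\qquad w=\tfrac{\sqrt5}3\,t .\]
So the four multiples of $\pi/3$ between $0$ and $3\pi/2$ correspond, in increasing order, to the round sphere, the squashed sphere, the structure on $S^3\times S^4$ and the new structure on $S^7$. We have not proved that $\Phi$ is monotone, or that every compact solution is symmetric under a reflection. Whether these four are the only compact, simply connected examples with principal orbit $G/K$ therefore remains open.
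\end{remark}

\end{document}
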